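\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{Cutoff for asymmetric exclusion processes with long jumps\\
via an order on interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the exclusion process with $k$ particles on a segment of $N$ sites has cutoff at time $(\sqrt k+\sqrt{N-k})^2/m$, for every irreducible finite range jump kernel of mean $m>0$. The associated biased card shuffle has cutoff at time $2N/m$. These statements were known for nearest neighbor jumps; with longer jumps the dynamics is in general neither reversible nor monotone, and its stationary law is unknown. We also treat monotone kernels whose forward jumps have only a first moment. The proof traps the process below a shrinking triangle, in the partial order of Ferrari, Lebowitz and Speer. An appendix derives the one hydrodynamic estimate that is needed.
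\end{abstract}

\noindent{\bf Key words:} exclusion process, card shuffling, mixing time, cutoff, coupling.

\noindent{\bf AMS Classification:} Primary: 60K35, 60J27. Secondary: 82C22.

\section{Introduction}

Fix a kernel $a:\Z\to[0,\infty)$ with $a(0)=0$, and let $\eta_t$ be the exclusion process with $k$ particles on $\Lambda=\{1,\dots,N\}$, where $1\le k<N$. Its generator is
\begin{equation}\label{gen}
Lf(\eta)=\sum_{x,y\in\Lambda}p(x,y;\eta)\,[f(\eta^{x,y})-f(\eta)],
\end{equation}
where $\eta^{x,y}$ is $\eta$ with the contents of $x$ and $y$ exchanged, and
\begin{equation}\label{rates}
p(x,y;\eta)=a(y-x)\,\eta(x)(1-\eta(y)).
\end{equation}
The same kernel defines a {\it biased card shuffle}. Cards numbered $1,\dots,N$ lie on the sites of $\Lambda$, and at rate $a(y-x)$ the cards at $x$ and $y$ are arranged so that the larger one is at $y$. The positions of the $k$ largest cards then evolve according to \eqref{gen}--\eqref{rates}.

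We assume that the mean $m=\sum_z z\,a(z)$ is finite and positive; negative means are reduced to this case by reflection. We also assume one of the following two conditions, for some integer $R\ge1$.
\begin{itemize}
\item[(F)] {\it Finite range:} $a(z)=0$ for $|z|>R$, and $1$ is a sum of elements of the support of $a$, repetitions being allowed.
\item[(M)] {\it Monotone rates:} $a(1)\ge a(2)\ge\cdots$, $\ a(-1)\ge a(-2)\ge\cdots$, and $a(z)=0$ for $z<-R$.
\end{itemize}
The second part of (F) holds whenever the random walk with kernel $a$ is irreducible on $\Z$, and also whenever $a(1)>0$. Under (M) the forward jumps may be unbounded.

We shall see that for $N\ge2R$ both the exclusion process and the shuffle have a unique stationary law $\pi$. For either of them let $d_N(t)$ be the total variation distance between $\pi$ and the law at time $t$, maximized over initial states, and put $\tmix(\varepsilon)=\inf\{t:d_N(t)\le\varepsilon\}$. There is {\it cutoff} if the leading asymptotics of $\tmix(\varepsilon)$ do not depend on $\varepsilon\in(0,1)$.

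The nearest neighbor case is well understood. Benjamini, Berger, Hoffman and Mossel \cite{BBHM} proved that the mixing time is of order $N$; see also \cite{GPR,LP}. Labb\'e and Lacoin \cite{LL} proved cutoff for both processes, and the cutoff profiles were found in \cite{BN,Zh}. These works use reversibility with respect to an explicit measure together with monotonicity, and the last two also use exact solvability.

A general kernel has none of these properties. Even the fact that the process on $\Z$ has an invariant blocking measure, which is the infinite volume counterpart of $\pi$, is a substantial theorem of Bramson and Mountford \cite{BM}. For symmetric rates, cutoff has recently been proved in great generality \cite{HKS}. For a general asymmetric kernel we know of no earlier determination of the mixing time, even up to a constant factor. Our result is that cutoff always occurs, at a time which depends on the kernel only through its mean.

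\begin{thm}\label{main}
Assume (F) or (M), and let $\varepsilon\in(0,1)$. If $N\to\infty$ and $k/N\to\alpha\in[0,1]$, then for the exclusion process
\begin{equation}
\frac{\tmix(\varepsilon)}N\longrightarrow\frac{(\sqrt\alpha+\sqrt{1-\alpha})^2}{m}.
\end{equation}
For the card shuffle, $\tmix(\varepsilon)/N\to2/m$.
\end{thm}

For example, suppose that each pair of cards at distance at most $r$ is compared at rate one, and is put in the wrong order with probability $q<1/2$. This is the noisy sorting process of \cite{GGL}, which was analyzed there for $r=1$ and $r=N$ and simulated in between. For every fixed $r$ it has cutoff at time $4N/[(1-2q)r(r+1)]$. We do not determine the width of the cutoff window.

Our method is related to that of Ferrari, Lebowitz and Speer \cite{FLS}. They attach clocks to pairs consisting of a labeled particle and a labeled hole, order configurations by the associated interfaces, and show that under suitable inequalities between rates one process stays below another. Their comparison is exact, but for a non-monotone kernel it requires a comparison process of smaller mean, and so cannot give the correct time. We compare, in the same order, with a deterministic interface, the boundary of a shrinking triangle in the plane of labels. This comparison holds only approximately, but its errors have exponential tails, uniformly in the volume and in time. The exact coupling of \cite{FLS} then carries the estimate to unbounded jumps, and to rates which depend on the position and the configuration.

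The main difficulty is that the hydrodynamic limit does not see $o(N)$ particles, whereas one particle left behind is enough to prevent mixing. This difficulty was identified in \cite{LL}, and solved there by nearest neighbor arguments. We overcome it by bending the triangle near its two ends. The idea of feeding a hydrodynamic limit into a Lyapunov function comes from \cite{BM}, and exponential weights on the area under an interface were used in \cite{GPR,LP,LL}.

Section~\ref{Construction} contains two constructions of the dynamics, and Section~\ref{Order} describes the order. Section~\ref{Result} states and proves the trapping estimate. In Section~\ref{Applications} we deduce Theorem~\ref{main} and some further consequences. The hydrodynamic input is treated in the appendix.

\section{Two constructions of the dynamics}\label{Construction}

Write $k'=N-k$ for the number of holes. Label the particles from the left and the holes from the right,
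\[
x_1<x_2<\dots<x_k,\qquad y_1>y_2>\dots>y_{k'},
\]
and relabel after every jump. The {\it height} $h(x)$ is the number of particles at or to the left of $x$. The map $\eta(x)\mapsto1-\eta(N+1-x)$ preserves the dynamics \eqref{gen}--\eqref{rates} and interchanges labeled particles with labeled holes. We call it the particle--hole symmetry.

\medskip\noindent{\bf Site clocks.}
Attach to each ordered pair $(x,y)$ of integers an independent Poisson process of rate $a(y-x)$, whose points we call {\it marks}. At a mark of $(x,y)$ a particle at $x$ moves to $y$ if $y$ is vacant. Marks with an end outside the interval on which the process lives are ignored. This constructs the process from all initial states at once, on $\Lambda$, on a half line, or on $\Z$, and it constructs the shuffle in the same way. If one configuration is contained in another, it remains so, and two configurations which have met stay together.

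Assume (F) and put $C_2=\sum_z(|z|+1)a(z)$. We record two facts.
\begin{itemize}
\item[(S1)] Each $x_i$ and each $y_j$ changes by at most $R$ at a time, and does so at rate at most $C_2$. Indeed, a jump changes $x_i$ only if $x_i$ lies in the closed interval between its two ends, and the same holds for $y_j$.
\item[(S2)] There is an integer $C_0>m$ with the following property. Suppose that two processes use the same marks, and that within distance $C_0T$ of $x$ they have the same sites and the same initial occupations. Then their net flows across the bond $(x,x+1)$ during $[0,T]$ are equal with probability tending to one as $T\to\infty$, uniformly in all the other data. Indeed, each end of the interval on which they are known to agree moves inward by at most $R$ at a time, at rate at most $C_2$, so any $C_0>RC_2$ will do.
\end{itemize}

\noindent{\bf Label clocks.}
The second construction is that of \cite{FLS}. It applies to \eqref{gen} with arbitrary rates $p$, bounded by a constant $P$ and vanishing unless $\eta(x)=1$ and $\eta(y)=0$. Attach to each pair of labels $(i,j)$ a forward and a backward Poisson clock, each of rate $P$. Every ring carries a uniform variable $U\in[0,P]$, and all these objects are independent. At a ring of the forward clock, particle $i$ and hole $j$ are exchanged if $x_i<y_j$ and $U<p(x_i,y_j;\eta)$. At a ring of the backward clock they are exchanged if $x_i>y_j$ and $U<p(x_i,y_j;\eta)$.

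\section{Diagrams and their order}\label{Order}

The {\it diagram} of a configuration is the set of {\it cells}
\[
D(\eta)=\{(i,j):x_i<y_j\}\subset\{1,\dots,k\}\times\{1,\dots,k'\}.
\]
It is a Young diagram: together with a cell it contains all cells with smaller coordinates. Its $i$th row has length
\begin{equation}\label{row}
r_i=k'+i-x_i ,
\end{equation}
the number of holes to the right of $x_i$. Hence, for a cell of the rectangle,
\begin{equation}\label{cell}
(i,j)\in D(\eta)\iff x_i\le k'+i-j\iff h(k'+i-j)\ge i .
\end{equation}
The empty diagram belongs to the {\it ground state}, in which the particles occupy the last $k$ sites. The particle--hole symmetry transposes diagrams.

Write $\eta\prec\bar\eta$ if $D(\eta)\subset D(\bar\eta)$. Equivalent conditions are that $h\le\bar h$, that $x_i\ge\bar x_i$ for all $i$, and that $y_j\le\bar y_j$ for all $j$. This is the order of \cite{FLS}. We say that rates $p$ are {\it dominated} by a kernel $\bar a$ if, whenever $\eta(x)=1$ and $\eta(y)=0$,
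\begin{equation}\label{dom}
\begin{aligned}
p(x,y;\eta)&\ge\bar a(z)&&\text{for }0<y-x\le z,\\
p(x,y;\eta)&\le\bar a(z)&&\text{for }y-x\le z<0.
\end{aligned}
\end{equation}

\begin{lemma}[Ferrari, Lebowitz and Speer]\label{fls}
Let $\eta_t$ have rates $p$ dominated by $\bar a$, let $\bar\eta_t$ have kernel $\bar a$, and construct both from the same label clocks. If $\eta_0\prec\bar\eta_0$, then $\eta_t\prec\bar\eta_t$ for all $t$.
\end{lemma}

In words, a forward jump removes a strip of cells from the rim of the diagram and a backward jump adds one. The smaller diagram loses a given cell more readily, and acquires it less readily. Since \cite{FLS} works on $\Z$, we recall the argument for the segment.

\medskip\proof
Suppose that $\eta\prec\bar\eta$ just before a clock of $(i,j)$ rings. Let $x,y$ and $\bar x,\bar y$ be the positions of particle $i$ and hole $j$ in the two configurations, so that $\bar x\le x$ and $y\le\bar y$. Counting particles to the left of a site, or holes to its right, shows that
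\[
\bar h\ge h+1\quad\text{on}\quad I=[\bar x,x)\cup[y,\bar y).
\]
A forward exchange in $\eta$ subtracts one from $h$ on $[x,y)$, and a backward exchange adds one on $[y,x)$. There are three cases.
\begin{enumerate}
\item The cell is in both diagrams, so $\bar x\le x<y\le\bar y$. Only the forward clock acts, and by \eqref{dom} $\bar\eta$ moves only if $\eta$ does.
\item The cell is in neither diagram, so $y\le\bar y<\bar x\le x$. Only the backward clock acts, and $\eta$ moves only if $\bar\eta$ does.
\item The cell is in $D(\bar\eta)$ only, so $y<x$ and $\bar x<\bar y$. The forward clock can move only $\bar\eta$, and the backward clock only $\eta$. Both $[\bar x,\bar y)$ and $[y,x)$ are contained in $I$.
\end{enumerate}
In each case $\bar h-h$ decreases by at most one, and only on $I$. \qed

\section{Statement and proof of the trapping estimate}\label{Result}

Fix $\rho\in(0,1)$ and put
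\[
s_1=\frac1\rho,\qquad s_2=\frac1{1-\rho},\qquad\lambda(i,j)=s_1i+s_2j .
\]
The level lines of $\lambda$ are the interfaces of density $\rho$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
\lambda(u,w)\ge(\sqrt u+\sqrt w)^2\qquad\text{for }u,w\ge0,
\end{equation}
and the right side is the infimum of the left side over $\rho$.

\begin{thm}\label{trap}
Let $a$ satisfy (F), and let $\rho\in(0,1)$ and $0<v<m$. There are constants $T,\mu,B>0$ and a nonnegative increasing function $Z$ on Young diagrams, all independent of $N$ and $k$, such that
\begin{equation}\label{Zbounds}
B^{-1}\max_{c\in D}e^{\mu\lambda(c)}\le Z(D)\le B\sum_{c\in D}e^{\mu\lambda(c)}
\end{equation}
for nonempty $D$, and such that the following holds. If $\eta_t$ has kernel $a$, or has any rates dominated by $a$, then from every initial state
\begin{equation}\label{drift}
\E Z(D(\eta_T))\le e^{-\mu vT}Z(D(\eta_0))+B .
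\end{equation}
\end{thm}

Thus the diagram is confined, up to an error with exponential tails, to a triangle $\{\lambda\le\text{const}\}$ whose size decreases at speed $v$; see \eqref{tail} below. For the rest of this section we assume (F).

We need two ways of showing that a cell disappears. The first works away from the axes of the label plane. It is a uniform version of the hydrodynamic limit, and is proved in the appendix.

\begin{lemma}\label{hydro}
For every $\beta>0$, the probability that
\[
h_T(x)\ge\max_{y\in\Z,\ |y-x|\le mT}\Bigl[h_0(y)-\frac{(mT-x+y)^2}{4mT}\Bigr]+\beta T
\]
tends to zero as $T\to\infty$ through the integers. The convergence is uniform over $N$, $k$, initial states, and sites $x$ such that $1\le x-C_0T$ and $x+C_0T\le N$.
\end{lemma}

The second works near the axes. It says that a barrier with a large spacing $S$ between its particles can be moved at almost the speed of a free particle.

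\begin{lemma}\label{sparse}
Let $0<u<m$. There is $\nu>0$ such that, for all sufficiently large $S$, every finite system of particles on $\{1,2,\dots\}$ satisfies
\[
\E\sum_ie^{\nu(Si-x_i(t))}\le e^{-\nu ut}\sum_ie^{\nu(Si-x_i(0))}.
\]
\end{lemma}

\proof
Put $Y_i=e^{\nu(Si-x_i)}$ and $Y=\sum_iY_i$. Choose $\nu$ so small that
\[
\kappa_0:=\sum_za(z)(1-e^{-\nu z})>\nu u .
\]
Call $i$ {\it free} if it is the last label or if $x_{i+1}>x_i+R$.

Let $i$ be free. Every forward jump of particle $i$ is allowed, and a jump of length $z$ increases $x_i$ by $z$. A backward jump of that particle, if it is allowed, decreases $x_i$ by at most its length. Jumps of particles with smaller labels cannot decrease $x_i$, and jumps of particles with larger labels do not change it. Hence $LY_i\le-\kappa_0Y_i$.

If $i$ is not free, then $Y_i\le e^{\nu(R-S)}Y_{i+1}$, and (S1) gives $LY_i\le C_2e^{\nu R}Y_i$. Summing over $i$,
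\[
LY\le-\kappa_0Y+(\kappa_0+C_2e^{\nu R})\,e^{\nu(R-S)}Y,
\]
which is at most $-\nu uY$ for large $S$. Since $Y$ is bounded, the lemma follows. \qed

We now bend the triangle. Put $\delta=(m-v)/4$. Fix an integer $K\ge\max(s_1,s_2)$ so large that Lemma~\ref{sparse} applies with $u=m/s_r$ and $S=1+K/s_r$, for $r=1$ and for $r=2$. For an integer $T$, to be chosen last, put $n=3C_0T$ and
\[
\phi(i,j)=\psi_1(i)+\psi_2(j),\qquad\psi_r(i)=K\min(i,n)+s_r(i-n)^+ .
\]
The slope of $\psi_r$ lies between $s_r$ and $K$, and $\lambda\le\phi\le\lambda+2Kn$.

Let $C_1=(3K+1)C_0$, and let $\|\cdot\|$ be the maximum norm. We say that a cell $c$ of the rectangle is {\it supported} if there is a cell $c'\in D(\eta_0)$ with
\begin{equation}\label{support}
\|c'-c\|\le C_1T\qquad\text{and}\qquad\phi(c')\ge\phi(c)+(m-\delta)T .
\end{equation}

\begin{lemma}\label{step}
There are numbers $\varepsilon_T\to0$ such that, for all $N$, $k$ and $\eta_0$, every unsupported cell $c$ with $\|c\|\ge C_1T+n$ satisfies $\P(c\in D(\eta_T))\le\varepsilon_T$.
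\end{lemma}

\proof
Let $c=(i,j)$ and $x=k'+i-j$. By \eqref{cell} we must bound the probability that $h_T(x)\ge i$. Note that $x\ge i$ and $N-x\ge j$. There are three cases.

\medskip\noindent
1. {\it $i>C_0T$ and $j>C_0T$.} Apply Lemma~\ref{hydro} with $\beta=\delta/(2K)$. It suffices to show that, for large $T$, the right side of the inequality in that lemma is less than $i$. Suppose that it is not. Then there is a site $y$ with $|y-x|\le mT$ such that $h_0(y)\ge i+u-\beta T$, where we write
\[
u=\frac{(mT-x+y)^2}{4mT},\qquad w=u+x-y=\frac{(mT+x-y)^2}{4mT}.
\]
Put $i'=\lceil i+u-\beta T\rceil$ and $j'=k'+i'-y$. If $\beta T\ge1$, then
\[
(i',j')=(i+u-e,\ j+w-e)\qquad\text{with }0\le e\le\beta T .
\]
Both coordinates are positive, because $\beta<C_0$. Since $i'\le h_0(y)\le\min(k,y)$, the cell $(i',j')$ lies in the rectangle, and by \eqref{cell} it belongs to $D(\eta_0)$. Its distance from $c$ is at most $C_0T$. Finally $\sqrt u+\sqrt w=\sqrt{mT}$, so \eqref{cs} gives
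\[
\phi(i',j')-\phi(i,j)\ge s_1u+s_2w-2K\beta T\ge(m-\delta)T .
\]
Thus $c$ is supported, a contradiction.

\medskip\noindent
2. {\it $i\le C_0T$.} Then $j\ge C_1T+n$. We claim that the initial row lengths satisfy
\begin{equation}\label{rows}
K(i'-i)+s_2(r_{i'}-j)\le(m-\delta)T\qquad\text{for }1\le i'\le\min(n,k).
\end{equation}
Observe that $\phi(i',j')-\phi(i,j)=K(i'-i)+s_2(j'-j)$ when $i'\le n\le j'$, and that $s_2C_1T\ge Kn+mT$. If $r_{i'}\ge j+C_1T$, then the cell $(i',j+C_1T)$ would support $c$, so this does not occur. If $r_{i'}\le j-C_1T$, the left side of \eqref{rows} is negative. In the remaining case \eqref{rows} holds because the cell $(i',r_{i'})$ does not support $c$.

With $S=1+K/s_2$, formula \eqref{row} turns \eqref{rows} into
\begin{equation}\label{positions}
Si'-x_{i'}(0)\le Si-x+(m-\delta)T/s_2 .
\end{equation}
If $k>n$, it follows that $x_n(0)\ge x+(n-i)-mT>x+C_0T$. Also $N\ge x+j>x+C_0T$.

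Now delete all particles with labels above $n$, and extend the segment to the half line. Nothing changes at or to the left of $x+C_0T$, so by (S2) the value of $h_T(x)$ is unchanged with probability $1-o(1)$. In the modified system we use Markov's inequality, Lemma~\ref{sparse} with $u=m/s_2$, and \eqref{positions}, and obtain
\[
\P(x_i(T)\le x)\le e^{-\nu(Si-x)}\,e^{-\nu mT/s_2}\sum_{i'}e^{\nu(Si'-x_{i'}(0))}\le n\,e^{-\nu\delta T/s_2}.
\]
This tends to zero.

\medskip\noindent
3. {\it $j\le C_0T$.} This follows from case 2 by the particle--hole symmetry, which interchanges $s_1$ and $s_2$. \qed

We also need a crude bound for cells far from the diagram. Let $r$ be the distance from $c=(i,j)$ to $D(\eta_0)\cup\{(0,0)\}$. Then $\max(i,j)\ge r$. If $j\ge r\ge1$, the cell $(i,j-r+1)$ is not in $D(\eta_0)$, so row $i$ must grow by at least $r$ in order to reach $c$. If $i\ge r\ge1$, the same is true of column $j$. Therefore (S1) gives
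\begin{equation}\label{crude}
\P(c\in D(\eta_T))\le\P\bigl({\rm Poisson}(C_2T)\ge r/R\bigr).
\end{equation}

\noindent{\bf Proof of Theorem~\ref{trap}.}
Let $g=\lfloor\delta T/K\rfloor$, with $T$ large enough that $g\ge1$, and let $\G=\{1,1+g,1+2g,\dots\}^2$. For a constant $\theta$ to be chosen, put $\mu=\theta/T$ and
\[
Z(D)=\sum_{c\in D\cap\G}e^{\mu\phi(c)} .
\]
This function is increasing in $D$. For a cell $c'$, let $\hat c'$ be the largest point of $\G$ with $\hat c'\le c'$ in both coordinates. If $c'\in D$, then
\begin{equation}\label{round}
\hat c'\in D,\qquad\|\hat c'-c'\|<g,\qquad\phi(\hat c')\ge\phi(c')-2\delta T .
\end{equation}
Together with $\lambda\le\phi\le\lambda+2Kn$, this gives \eqref{Zbounds}. Since $T/g\le2K/\delta$, there is a constant $A$, independent of $T$ and $\theta$, such that for every $b\ge0$ at most $A(b+1)^2$ points of $\G$ lie within distance $bT+g$ of any given point.

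Suppose first that $\eta_t$ has kernel $a$, and write $Z_t=Z(D(\eta_t))$. Then
\[
\E Z_T=\sum_{c}e^{\mu\phi(c)}\,\P(c\in D(\eta_T)),
\]
where $c$ runs over the points of $\G$ in the rectangle. We divide these points into three classes.

\medskip\noindent
1. {\it Cells with $\|c\|<C_1T+n$.} They contribute at most a constant, which depends on $T$ and $\theta$ but not on $N$, $k$ or $\eta_0$.

\medskip\noindent
2. {\it The other supported cells.} For such a cell $c$ choose $c'$ as in \eqref{support}. By \eqref{round}, $\hat c'$ is within distance $C_1T+g$ of $c$, and
\[
e^{\mu\phi(c)}\le e^{-\theta(m-3\delta)}e^{\mu\phi(\hat c')}.
\]
This class therefore contributes at most $A(C_1+1)^2e^{-\theta(m-3\delta)}Z_0$. Since $v=m-4\delta$, we can fix $\theta$, independently of $T$, so that this is at most $\frac12e^{-\theta v}Z_0$.

\medskip\noindent
3. {\it The remaining cells.} Let $c'$ be a point of $D(\eta_0)\cup\{(0,0)\}$ nearest to $c$, and put $\hat c'=(0,0)$ if $c'=(0,0)$. Let $b\ge0$ be the integer with $bT\le\|c-c'\|<(b+1)T$. Then $\hat c'$ is within distance $(b+1)T+g$ of $c$, and
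\[
\phi(c)\le\phi(\hat c')+2K(b+1)T+2\delta T .
\]
By Lemma~\ref{step} and \eqref{crude}, this class contributes at most $(Z_0+1)\Sigma_T$, where
\[
\Sigma_T=\sum_{b\ge0}A(b+2)^2e^{2\theta(K(b+1)+\delta)}
\min\bigl\{\varepsilon_T,\ \P({\rm Poisson}(C_2T)\ge bT/R)\bigr\}.
\]
For $b\ge eC_2R$ and $T\ge1$ the Poisson probability is at most $(eC_2R/b)^{b/R}$, which decays faster than exponentially in $b$. Dominated convergence gives $\Sigma_T\to0$, and we fix $T$ so that $\Sigma_T\le\frac12e^{-\theta v}$.

\medskip
Adding the three contributions proves \eqref{drift} for the kernel $a$. If instead the rates of $\eta_t$ are dominated by $a$, start a process with kernel $a$ from the same state and apply Lemma~\ref{fls}. Since $Z$ is increasing, \eqref{drift} holds for $\eta_t$ as well. \qed

\section{Applications to mixing}\label{Applications}

Assume now (F) or (M). The conclusion of Theorem~\ref{trap} holds in both cases, for every $\rho\in(0,1)$ and $0<v<m$. Indeed, under (M) the rates are dominated by the truncated kernel $a(z){\bf1}\{z\le R'\}$. That kernel satisfies (F), because $a(1)>0$, and its mean exceeds $v$ when $R'$ is large.

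Below, $C$ and $\kappa$ denote positive constants which depend only on $a$, $\rho$ and $v$. By \eqref{Zbounds}, $Z\le Ce^{\mu\lambda(k,k')}$ for every state. Iterating \eqref{drift} from time $t-T\lfloor t/T\rfloor$, we get
\begin{equation}\label{moment}
\E Z(D(\eta_t))\le Ce^{\mu(\lambda(k,k')-vt)}+C\qquad\text{for all }t\ge0 .
\end{equation}
Hence, for all $t,u\ge0$ and every initial state,
\begin{equation}\label{tail}
\P\Bigl(\lambda(c)\ge(\lambda(k,k')-vt)^++u\ \text{ for some }c\in D(\eta_t)\Bigr)\le Ce^{-\mu u}.
\end{equation}
Letting $t\to\infty$ shows that every stationary law $\pi$ satisfies
\begin{equation}\label{stat}
\pi\bigl(\lambda(c)\ge u\ \text{ for some }c\in D(\eta)\bigr)\le Ce^{-\mu u}.
\end{equation}

\begin{thm}\label{upper}
Let $N\ge2R$, and let $\eta_t$ and $\xi_t$ be two copies of the exclusion process with $k$ particles, constructed from the same site clocks. Then, for all initial states,
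\[
\P(\eta_t\ne\xi_t)\le C\exp\{-\kappa(t-\lambda(k,k')/v)\}.
\]
\end{thm}

\proof
Put $\gamma=e^{-\mu vT}$, $M=4B/(1-\gamma)$ and $V=Z(D(\eta))+Z(D(\xi))$. By \eqref{drift}, $\E V_T\le\gamma V_0+2B$.

We first show that if $V_0\le M$, then $\eta_T=\xi_T$ with probability at least some $p_0>0$ which does not depend on $N$ or $k$. By \eqref{Zbounds} there is an interval $J\subset\Lambda$, of bounded length and with at least $2R$ sites, such that both configurations are empty to the left of $J$ and full to its right.

Any two sites $x<y$ of $J$ are joined by a path from $x$ to $y$ inside $J$ with steps in the support of $a$. Under (M) we may use unit steps. Under (F), write $y-x$ as a sum of such steps. As long as the unused steps include both signs, take a positive one from the left half of $J$ and a negative one from the right half. The steps which then remain lead monotonically to $y$.

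Call a site a discrepancy if $\eta$ and $\xi$ differ there. If $\eta\ne\xi$, discrepancies of both types are present. Among the paths in $J$ which lead from a discrepancy to one of the opposite type, take a shortest one. It is self-avoiding, and none of its interior sites is a discrepancy. So the two configurations have the same number of particles on it. Applying marks to its successive edges, and repeating this as many times as there are edges, moves those particles to the end of the path in both configurations. Two discrepancies disappear, and no site off the path is changed. Continuing in this way, we obtain a sequence of marks in $J$, of bounded length, which makes the configurations equal.

As long as the configurations are empty to the left of $J$ and full to its right, only marks with both ends within distance $R$ of $J$ can affect them. With probability bounded below, the marks of this kind in $[0,T]$ are exactly the prescribed ones, in the prescribed order. This gives $p_0$.

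The rest is a standard form of Harris' argument; compare \cite{HM}. Let $Q=4B/p_0$ and $W=(V+Q){\bf1}\{\eta\ne\xi\}$. If $\eta_0\ne\xi_0$, then
\[
\E W_T\le\begin{cases}
\gamma V_0+(1-p_0/2)Q,&V_0\le M,\\[2pt]
\frac12(1+\gamma)V_0+Q,&V_0>M.
\end{cases}
\]
In both cases $\E W_T\le\gamma'W_0$ with a constant $\gamma'<1$, and this also holds when $\eta_0=\xi_0$. By \eqref{moment}, $\E W_t\le C$ at time $t=\lambda(k,k')/v$. Iterating from that time proves the theorem. \qed

The theorem implies that the stationary law of the exclusion process is unique, and that $d_N(t)$ obeys the same bound. For the shuffle take $\rho=1/2$, so that $\lambda(k,k')=2N$ for every $k$. Two arrangements of the cards coincide as soon as the sets occupied by their $k$ largest cards coincide for every $k$. So the shuffle also has a unique stationary law, and
\begin{equation}\label{shuffle}
d_N(t)\le CN\exp\{-\kappa(t-2N/v)\}.
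\end{equation}

\noindent{\bf Proof of Theorem~\ref{main}.}
Put $t_*=(\sqrt\alpha+\sqrt{1-\alpha})^2/m$. The upper bounds follow from Theorem~\ref{upper} and \eqref{shuffle}, on letting $v\uparrow m$ and optimizing over $\rho$ as in \eqref{cs}. The lower bound for the shuffle follows from the lower bound for the exclusion process with $k=\lfloor N/2\rfloor$, since projection decreases total variation distance.

It remains to prove that $d_N(sN)\to1$ for the exclusion process when $0<s<t_*$. Start with the particles on $\{1,\dots,k\}$. By \eqref{stat} it is enough to show that, with probability tending to one, $D(\eta_{sN})$ contains a cell at distance of order $N$ from the origin.

Suppose that $\alpha=0$, so that $ms<1$. With site clocks, $\eta_t$ contains the process consisting of a single particle started at $1$. On the half line this particle has asymptotic speed $m$: it stays to the right of a free walk with kernel $a$, so only finitely many of its jumps are suppressed. With probability tending to one it therefore stays below $(1+ms)N/2$ up to time $sN$, and on that event the right end of $\Lambda$ does not affect it. Then \eqref{row} gives $r_1\ge(1-ms)N/2-k$, as required. The case $\alpha=1$ follows by the particle--hole symmetry.

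Suppose that $0<\alpha<1$, and put
\[
\rho=\frac{\sqrt\alpha}{\sqrt\alpha+\sqrt{1-\alpha}},\qquad b=m(1-2\rho).
\]
We follow the characteristic $k+bt$. For $t\le t_*N$ it stays between $\alpha N$ and $(1-\alpha)N$, up to $o(N)$. Let $x=\lfloor k+bsN\rfloor$ and
\[
i_*=\alpha-m\rho^2s,\qquad j_*=1-\alpha-m(1-\rho)^2s .
\]
Both numbers are positive, $k'-x=(j_*-i_*)N+o(N)$, and $\lambda(i_*,j_*)=m(t_*-s)$. We show that
\begin{equation}\label{lln}
h_{sN}(x)/N\to i_*\qquad\text{in probability}.
\end{equation}
By \eqref{cell}, this provides the required cell.

If $h_{sN}(x)\ge(i_*+\beta)N$ with $\beta>0$, then by \eqref{cell} the diagram contains a cell at which $\lambda$ is at least $(m(t_*-s)+\beta)N-o(N)$. Since $\lambda(k,k')/N\to mt_*$, estimate \eqref{tail}, with $v$ close to $m$, shows that the probability of this tends to zero. Thus \eqref{lln} will follow from
\begin{equation}\label{mean}
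\liminf_{N\to\infty}\E h_{sN}(x)/N\ge i_* .
\end{equation}

Let $\chi$ be a smooth probability density supported in $[0,\beta]$, where $0<\beta<\min(\alpha,1-\alpha)$. Put
\[
\omega_t(z)=\frac1N\,\chi\Bigl(\frac{z-k-bt}N\Bigr),\qquad H(t)=\sum_z\omega_t(z)\,\E h_t(z).
\]
Let ${\cal J}_z(\eta)$ be the net rate at which particles cross the bond $(z,z+1)$. Summation by parts gives
\begin{equation}\label{Hprime}
H'(t)=\sum_z\omega_t(z)\,\E\bigl[b\,\eta_t(z)-{\cal J}_z(\eta_t)\bigr]+O(1/N).
\end{equation}

Extend configurations by zero outside $\Lambda$, and average the law of $\eta_t(z+\cdot)$ over $z$ and $t\in[0,sN]$ with weights proportional to $\omega_t(z)$. These weights vary slowly, and are supported at distance of order $N$ from the ends of $\Lambda$. Every weak limit point of the averages is therefore translation invariant and annihilates $Lf$ for local $f$, where $L$ is now the generator on $\Z$. It is thus stationary for the process on $\Z$. By \cite[Theorem VIII.3.9]{Li}, a translation invariant stationary law is a mixture of Bernoulli product measures, provided that for any two sites the underlying walk can go from one of them to the other. This condition holds under (F) and under (M).

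Since $\sum_z|z|a(z)<\infty$, the current on $\Z$ is a continuous function of the configuration, and it differs from ${\cal J}_z$ by $o(1)$ on the support of the weights. Under the Bernoulli measure of density $u$ its mean is $mu(1-u)$, and
\[
bu-mu(1-u)=m(u-\rho)^2-m\rho^2\ge-m\rho^2 .
\]
Integrating \eqref{Hprime}, we obtain $H(sN)\ge H(0)-m\rho^2sN-o(N)$. Now $H(0)=k+O(1)$, and $|H(sN)-\E h_{sN}(x)|\le\beta N+O(1)$. Letting $\beta\to0$ proves \eqref{mean}. \qed

Two further consequences concern the shuffle, although its stationary law is not explicit. First, in that law the probability that a given card lies at distance at least $u$ from its sorted position is at most $Ce^{-\kappa u}$, uniformly in $N$ and in the card. Indeed, such a displacement produces a first row or first column of length at least $u$ in one of the associated exclusion processes, and \eqref{stat} applies. Second, every nonzero eigenvalue $\zeta$ of the generator has ${\rm Re}\,\zeta\le-\kappa$, uniformly in $N$. This follows from \eqref{shuffle} and the general inequality $2d_N(t)\ge e^{t\,{\rm Re}\,\zeta}$.

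Finally, the upper bound needs neither translation invariance nor rates of the form \eqref{rates}.

\begin{thm}\label{general}
Let $a$ satisfy (F) and have mean $m>0$. For each $N$ and $k$ let $p$ be rates which are dominated by $a$ and bounded by a fixed constant $P$. Then the process \eqref{gen} has a unique stationary law, and if $k/N\to\alpha$,
\[
\limsup_{N\to\infty}\frac{\tmix(\varepsilon)}N\le\frac{(\sqrt\alpha+\sqrt{1-\alpha})^2}m .
\]
\end{thm}

\proof
Run two copies independently until they meet, and together afterwards. Inequality \eqref{drift} holds for each of them. By \eqref{dom}, unit forward jumps have rate at least $\max_{z>0}a(z)>0$, and backward jumps longer than $R$ have rate zero. A configuration which is empty to the left of a bounded interval and full to its right therefore admits only boundedly many jumps. With probability bounded below it reaches the ground state by unit forward jumps, and remains there until time $T$. This supplies the constant $p_0$ in the proof of Theorem~\ref{upper}. The rest of that proof is unchanged, with the constants now depending also on $P$. We conclude by letting $v\uparrow m$ and optimizing over $\rho$. \qed

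\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We prove Lemma~\ref{hydro}. We use the hydrodynamic limit, which goes back to Rezakhanlou \cite{Re} for product initial measures. For arbitrary initial states it is due to Bahadoran, Guiol, Ravishankar and Saada \cite{BGRS}, whose theorem contains the following statement.

Let $a$ satisfy (F), and let $\eta^T_0$ be deterministic configurations on $\Z$ whose empirical measures $T^{-1}\sum_x\eta_0^T(x)\delta_{x/T}$ converge vaguely to $u_0(\xi)\,d\xi$. Then the empirical measures at time $T$ converge vaguely, in probability, to $u(1,\xi)\,d\xi$, where $u$ is the entropy solution of
\begin{equation}
\partial_tu+\partial_\xi\bigl(mu(1-u)\bigr)=0,\qquad u(0,\cdot)=u_0 .
\end{equation}

Suppose that $u_0$ has compact support, and put $H_0(\xi)=\int_{-\infty}^\xi u_0$. The Hopf--Lax formula \cite[Sections 3.3 and 3.4]{Ev} gives
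\begin{equation}\label{lax}
\int_{-\infty}^0u(1,\xi)\,d\xi=\max_{|\zeta|\le m}\Bigl[H_0(\zeta)-\frac{(m+\zeta)^2}{4m}\Bigr].
\end{equation}
The restriction to $|\zeta|\le m$ is harmless: since $0\le u_0\le1$, the expression in brackets is nondecreasing for $\zeta\le-m$ and nonincreasing for $\zeta\ge m$.

\medskip\noindent{\bf Proof of Lemma~\ref{hydro}.}
If the lemma is false, there is a sequence $T\to\infty$, with corresponding segments, initial states and sites $x$, along which the probability in question stays bounded away from zero. Translate so that $x=0$. Delete all particles outside $[-C_0T,C_0T]$, and let the others evolve on $\Z$. This changes $h_0$ by a constant on $[-C_0T,C_0T]$. By (S2), with probability $1-o(1)$ it changes $h_T(0)$ by the same constant. So it is enough to reach a contradiction for the modified process.

Its rescaled initial heights $h_0(\lfloor\xi T\rfloor)/T$ converge uniformly, along a subsequence, to a function $H_0$ whose derivative $u_0$ takes values in $[0,1]$ and is supported in $[-C_0,C_0]$. The hydrodynamic limit applies along this subsequence. Both the particle system and the limiting equation conserve mass, and the total masses converge, so the vague convergence at time $T$ is weak convergence. Hence $h_T(0)/T$ converges in probability to the left side of \eqref{lax}. The maximum in Lemma~\ref{hydro}, divided by $T$, converges to the right side of \eqref{lax}. The probability in question therefore tends to zero, which is the desired contradiction. \qed

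\end{document}
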